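\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\ee}{{\rm e}}
\newcommand{\cC}{\mathcal C}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ppi}{\boldsymbol\pi}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Incompatibility of stability and locality\\ for Finslerian Ricci curvature bounds}
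\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A synthetic lower bound on the Ricci curvature is expected to hold on the smooth spaces with that bound, to pass to measured Gromov--Hausdorff limits, and to be local. For Riemannian manifolds the $\RCD$ condition meets all three requirements. We show that for Finsler manifolds no nontrivial condition does. Given $K\in\R$ and $N>4$, a stable and local class containing the closed reversible Finsler manifolds with $\Ric_N\ge K$ contains every compact geodesic metric measure space. This remains true if one only asks for Finsler structures that are bi-Lipschitz to Riemannian ones with a constant arbitrarily close to $1$. The same construction shows that, for every $K\in\R$ and $N>3$, the spaces satisfying $\CD(K,N)$ locally are dense among all compact geodesic metric measure spaces.
\end{abstract}

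\section{Introduction}

The curvature-dimension condition $\CD(K,N)$ of Lott--Villani \cite{LV} and Sturm \cite{S1,S2} expresses a lower bound on the Ricci curvature through the convexity of an entropy along Wasserstein geodesics. It is stable under measured Gromov--Hausdorff convergence. It is also consistent with the smooth theory, both for Riemannian manifolds and, by a theorem of Ohta \cite{O}, for Finsler manifolds.

A curvature bound should moreover be local, and here the situation is more delicate. Rajala \cite{R} found non-convex subsets of $(\R^2,\|\cdot\|_\infty)$ that satisfy $\CD(0,4)$ locally and violate any prescribed $\CD(K,N)$ globally. On the other hand, Cavalletti and Milman \cite{CM} proved the local-to-global property for essentially non-branching spaces. Their proof goes through the condition $\CD^1(K,N)$, which comes from $L^1$-Optimal Transport. In the same class of spaces, Cavalletti, Gigli and Santarcangelo \cite{CGS} identified $\CD^1(K,N)$ with displacement convexity along $W_1$-geodesics, denoted $\CD_1(K,N)$.

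Essential non-branching is lost in the limit, already for normed planes. The very strict $\CD$ condition of Schultz \cite{Sch}, another refinement of $\CD$, is not stable either, as shown by Magnabosco \cite{M}. The $\RCD(K,N)$ condition \cite{AGS,G} is both stable and local \cite{EKS,CM}, but it excludes every non-Riemannian Finsler manifold. Each of these facts concerns one particular definition. They leave open whether some other definition, perhaps unrelated to Optimal Transport, could have all three properties.

We prove that there is none. Call a Finsler structure $F$ \emph{$\lambda$-Riemannian} if $F\le|\cdot|_g\le\lambda F$ for some Riemannian metric $g$.

\begin{theorem}\label{T:nogo}
Let $K\in\R$, $N\in(4,\infty]$ and $\lambda>1$. Let $\cC$ be a class of compact geodesic metric measure spaces with the following properties.
\begin{enumerate}
\item[\rm(C)] \emph{Consistency.} $\cC$ contains every closed, reversible, $\lambda$-Riemannian weighted Finsler $4$-manifold with $\Ric_N\ge K$.
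\item[\rm(S)] \emph{Stability.} $\cC$ is closed under measured Gromov--Hausdorff convergence.
\item[\rm(L)] \emph{Locality.} A compact geodesic metric measure space belongs to $\cC$ if each of its points has an open neighbourhood isomorphic to an open subset of a member of $\cC$.
\end{enumerate}
Then $\cC$ contains every compact geodesic metric measure space. The same holds for $N\in(3,\infty]$ if in {\rm(C)} closed $4$-manifolds are replaced by compact $3$-manifolds with totally geodesic boundary.
\end{theorem}

The assumption $\lambda>1$ is sharp, since for $\lambda=1$ the compact $\RCD(K,N)$ spaces satisfy (C), (S) and (L). For the Lott--Sturm--Villani condition itself we obtain the following.

\begin{theorem}\label{T:dense}
Let $K\in\R$ and $N\in(3,\infty)$. Every compact geodesic metric measure space is a measured Gromov--Hausdorff limit of compact geodesic spaces that satisfy both $\CD(K,N)$ and $\CD_1(K,N)$ locally.
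\end{theorem}

The closest earlier result is Rajala's counterexample, and the idea that flat pieces in a unit sphere can separate local from global convexity is his. His theorem concerns the particular condition $\CD(0,4)$, so it does not rule out a stronger condition that globalises. Our local models are limits of smooth Finsler manifolds, so no consistent and stable definition can discard them. Moreover, $K$ may be as large as we like and every global geometry is approximated. Theorem \ref{T:dense} may be compared with Lohkamp's density theorems for metrics of negative Ricci curvature \cite{L}, although the methods are unrelated.

The examples are products $M\times Z$, where $M$ is an arbitrary weighted Riemannian manifold and $Z$ is small and positively curved. The unit ball of the norm is the sum of the Riemannian unit ball and a small flat disc tangent to $Z$. We smooth this norm by replacing the disc with an ellipsoid of thickness proportional to $\ve\sqrt{u}$, where $u$ is a function on $Z$. As $\ve\to0$ the function $u$ disappears from the distance, but it stays in the geodesic equation, where it acts as a potential. Geodesics that move fast in $Z$ see the curvature of $Z$. The others are focused by the potential near a minimum of $u$. Since the minimum can be placed anywhere without changing the limit, every point has a positively curved neighbourhood.

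\section{Background material}

A \emph{metric measure space} $(X,\sfd,\mm)$ will be a compact geodesic space with a finite Borel measure of full support, unless stated otherwise. An \emph{isomorphism} between subsets of two such spaces is a bijection preserving distance and measure. We say that $X_j\to X$ in the \emph{measured Gromov--Hausdorff} sense if there are Borel $\ve_j$-isometries $f_j:X_j\to X$, with $\ve_j\to0$, such that $(f_j)_\sharp\mm_j\to\mm$ weakly. Uniform convergence of distances on a fixed space with a fixed measure is a special case.

\subsection{Weighted Finsler manifolds}\label{Ss:finsler}

All manifolds are connected. A \emph{Finsler structure} on a $d$-manifold $X$ is a function $F$ on $TX$, smooth away from the zero section, whose restriction to each tangent space is a norm with $F^2$ strongly convex. In particular $F$ is reversible. It induces a length distance. A \emph{weighted} Finsler manifold also carries a measure $\mm$ with smooth positive density.

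For the manifolds with boundary that we construct, $F$ extends smoothly to the double by reflection, and we speak of a \emph{mirror boundary}. Such a boundary is totally geodesic, being fixed by an isometry. Folding the double onto $X$ preserves lengths, so $X$ is isometrically embedded in it. A minimizing geodesic of the double between interior points of $X$ stays in $X$, since otherwise folding would produce a minimizing curve with a corner.

We recall the weighted Ricci curvature from \cite{O,Sh}. In coordinates $(x,V)$ on $TX$, write the geodesic equation as $\ddot x^i+2G^i(x,\dot x)=0$, let $\mm=\sigma\,dx$, and let $\mathcal D=V^j\partial_{x^j}-2G^j\partial_{V^j}$ be the derivative along the geodesic flow. The Ricci curvature and the $S$-curvature are
\begin{equation}\label{E:RicS}
\Ric=2\partial_{x^i}G^i-\mathcal D(\partial_{V^i}G^i)-\partial_{V^j}G^i\,\partial_{V^i}G^j,
\qquad
S=\partial_{V^i}G^i-\mathcal D\log\sigma .
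\end{equation}
For $N\in(d,\infty]$ one sets
\[
\Ric^F_N=\Ric+\mathcal DS-\frac{S^2}{N-d},
\]
and $\Ric_N\ge K$ means that $\Ric_N^F(V)\ge K$ whenever $F(V)=1$. This bound becomes weaker as $N$ increases. For a Riemannian metric $g$ and $\mm=e^{-\psi}\vol_g$ one recovers
\[
\Ric_N^{g,\psi}(V)=\Ric_g(V,V)+\Hess\psi(V,V)-\frac{\langle\nabla\psi,V\rangle^2}{N-d}.
\]

The second derivatives of $G$ cancel in $\Ric+\mathcal DS$. This is what will allow us to control the curvature of a degenerating family of norms.

\begin{lemma}\label{L:compare}
Let $F$ be a Finsler structure and $g$ a Riemannian metric on a $d$-manifold, and let $\mm=e^{-\psi}\vol_g$. Write the geodesic equation of $F$ as $\nabla_{\dot\gamma}\dot\gamma=f(\dot\gamma)$, where $\nabla$ is the Levi-Civita connection of $g$. Then, for $d<N'<N<\infty$ and $V\neq0$,
\[
\Ric_N^F(V)\ge\Ric_{N'}^{g,\psi}(V)-\dv f+\langle f,\nabla\psi\rangle-\frac14\tr\big((Df)^2\big)-\frac{(\tr Df)^2}{4(N-N')} .
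\]
Here $\dv f=\partial_{x^i}f^i$ and $Df=(\partial_{V^j}f^i)$ are computed at $V$, in $g$-normal coordinates centred at the foot point of $V$.
\end{lemma}

\begin{proof}
By \eqref{E:RicS},
\[
\Ric+\mathcal DS=2\partial_{x^i}G^i-\partial_{V^j}G^i\,\partial_{V^i}G^j-\mathcal D^2\log\sigma .
\]
We have $2G^i=\Gamma^i_{jk}V^jV^k-f^i$ and $\log\sigma=\log\sqrt{\det g}-\psi$. At the centre of normal coordinates, $\Gamma$ and the first derivatives of $g$ vanish, and $(\Ric_g)_{jk}=\partial_i\Gamma^i_{jk}-\partial_j\partial_k\log\sqrt{\det g}$. Therefore
\begin{align*}
\Ric+\mathcal DS&=\Ric_g(V,V)+\Hess\psi(V,V)-\dv f-\tfrac14\tr\big((Df)^2\big)+\langle f,\nabla\psi\rangle,\\
S&=\langle\nabla\psi,V\rangle-\tfrac12\tr Df .
\end{align*}
The claim follows from the inequality
\begin{equation}\label{E:CS}
\frac{(x_1+x_2)^2}{a_1+a_2}\le\frac{x_1^2}{a_1}+\frac{x_2^2}{a_2},\qquad a_1,a_2>0,
\end{equation}
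with $a_1=N'-d$ and $a_2=N-N'$.
\end{proof}

\subsection{Curvature-Dimension conditions}

For $N\in(1,\infty)$ and a probability measure $\mu=\rho\mm+\mu^s$, with $\mu^s\perp\mm$, put $S_N(\mu|\mm)=-\int\rho^{1-1/N}d\mm$. This functional is weakly lower semicontinuous \cite[Lemma 1.1]{S2}. Let $\mathfrak s_\kappa$ solve $\mathfrak s''+\kappa\mathfrak s=0$ with $\mathfrak s(0)=0$ and $\mathfrak s'(0)=1$. The distortion coefficients are
\[
\tau_{K,N}^{(t)}(\theta)=t^{1/N}\left(\frac{\mathfrak s_{K/(N-1)}(t\theta)}{\mathfrak s_{K/(N-1)}(\theta)}\right)^{1-1/N},
\]
with value $t$ at $\theta=0$ and value $+\infty$ when $K\theta^2\ge(N-1)\pi^2$. We write $\ee_t(\gamma)=\gamma_t$.

\begin{definition}\label{D:CD}
Let $p\in\{1,2\}$. The space $(X,\sfd,\mm)$ satisfies $\CD_p(K,N)$ if, for all probability measures $\mu_0=\rho_0\mm$ and $\mu_1=\rho_1\mm$, there is a probability measure $\ppi$ on constant speed geodesics with the following properties. The measure $(\ee_0,\ee_1)_\sharp\ppi$ is a $W_p$-optimal coupling of $\mu_0$ and $\mu_1$, the measures $\mu_t=(\ee_t)_\sharp\ppi$ are absolutely continuous, and
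\begin{equation}\label{E:CD}
S_{N'}(\mu_t|\mm)\le-\int\Big[\tau_{K,N'}^{(1-t)}(\sfd(\gamma_0,\gamma_1))\rho_0^{-1/N'}(\gamma_0)+\tau_{K,N'}^{(t)}(\sfd(\gamma_0,\gamma_1))\rho_1^{-1/N'}(\gamma_1)\Big]d\ppi(\gamma)
\end{equation}
for all $t\in[0,1]$ and $N'\ge N$. The condition holds \emph{locally} if every point has a neighbourhood such that this is true whenever $\mu_0$ and $\mu_1$ are supported in it. We write $\CD$ for $\CD_2$.
\end{definition}

By \cite[Theorem 1.2]{O}, a closed weighted Finsler manifold with $\Ric_N\ge K$ satisfies $\CD(K,N)$. The proof uses the curvature bound only along the geodesics that carry the transport. Applied in the double, it therefore covers compact manifolds with mirror boundary as well. These spaces are non-branching. Hence, after normalizing the mass, they satisfy $\CD^1(K,N)$ by \cite{CM} and $\CD_1(K,N)$ by \cite[Theorem 1.1]{CGS}.

We only need an elementary case of stability.

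\begin{lemma}\label{L:stable}
Let $K\ge0$. Let $(X,F_j,\mm)$ be compact weighted Finsler manifolds, closed or with mirror boundary, with the same $X$ and $\mm$ and with $\Ric_N\ge K+1$. If their distances $\sfd_j$ satisfy $\sfd_j/\sfd\to1$ uniformly off the diagonal, then $(X,\sfd,\mm)$ satisfies $\CD(K,N)$ and $\CD_1(K,N)$.
\end{lemma}

\begin{proof}
Fix $p$, $\mu_0$ and $\mu_1$, and let $\ppi_j$ be given by Definition \ref{D:CD} for $\sfd_j$. These measures are concentrated on equi-Lipschitz curves. A subsequence therefore converges to a measure $\ppi$ on $\sfd$-geodesics, whose endpoint coupling is $W_p$-optimal for $\sfd$.

By the Bonnet--Myers theorem \cite{S2}, the diameters are at most $\pi\sqrt{(N-1)/(K+1)}$. On this range the coefficients $\tau^{(t)}_{K,N'}$ are continuous and bounded. The function $\rho_i^{-1/N'}$ can be approximated in $L^1(\mu_i)$ by continuous functions, and the marginals $\mu_i$ do not depend on $j$. Thus the right-hand side of \eqref{E:CD} passes to the limit, while the left-hand side is lower semicontinuous. Finally, letting $N'\to\infty$ in \eqref{E:CD} shows that the absolutely continuous part of $\mu_t$ has mass $1$.
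\end{proof}

\section{Flexibility of local Ricci curvature bounds}

Let $(M,g_M)$ and $(Z,g_Z)$ be Riemannian manifolds and let $g=g_M+g_Z$. On $M\times Z$ we write points as $(y,z)$, vectors as $V=(v,w)$ and covectors as $\xi=(P,q)$. Fix $s\in(0,1]$, and let $F_0$ be the continuous norm dual to
\begin{equation}\label{E:H0}
H_0(P,q)=\sqrt{|P|^2+|q|^2}+s|q| .
\end{equation}
Since $H_0(P,0)=|P|$ and $H_0\ge|\cdot|_g$, we have $|v|\le F_0(v,w)\le|V|_g$. The length distance $\sfd$ of $F_0$ therefore satisfies
\begin{equation}\label{E:dist}
\sfd_M(y,y')\le\sfd\big((y,z),(y',z')\big)\le\sfd_M(y,y')+\sfd_Z(z,z').
\end{equation}

We use two fibres $Z_r$, of dimension $k=2$ and $k=1$. Fix $N_2>k$. For $k=2$, $Z_r$ is the round sphere of radius $r$ with constant density. For $k=1$, $Z_r$ is the interval $[-r,r]$ with density proportional to $\cos^{N_2-1}(z/r)$. In both cases we normalize the measure $\mm_Z=e^{-\psi_Z}\vol_{g_Z}$ to have mass $1$, and
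\begin{equation}\label{E:fibre}
\Ric_{N_2}^{g_Z,\psi_Z}(w)\ge L_r|w|^2,\qquad L_r=\frac{\min\{1,N_2-1\}}{r^2}.
\end{equation}

Theorems \ref{T:nogo} and \ref{T:dense} will follow from the next statement.

\begin{theorem}\label{T:main}
Let $(M,g_M,\mm_M=e^{-\psi_M}\vol_{g_M})$ be a closed weighted Riemannian manifold of dimension $n\ge2$. Let $K\in\R$, $s\in(0,1]$, $k\in\{1,2\}$, $N_2>k$ and $N\in(n+N_2,\infty)$. For all sufficiently small $r>0$, the space
\[
X_r=(M\times Z_r,\sfd,\mm_M\otimes\mm_Z)
\]
has the following property. For each $x\in X_r$ there are Finsler structures $F_\ve$, $\ve\in(0,1]$, and a smooth positive measure $\hat\mm$ on $\hat X=S^n\times Z_r$, such that:
\begin{enumerate}
\item[\rm(1)] $(\hat X,F_\ve,\hat\mm)$ satisfies $\Ric_N\ge K$, is $(1+s)\sqrt{1+2\ve^2}$-Riemannian, and has mirror boundary if $k=1$;
\item[\rm(2)] the distances $\sfd_\ve$ of $F_\ve$ satisfy $\sfd_\ve\le\hat\sfd\le(1+3\ve)\sfd_\ve$ for a distance $\hat\sfd$ independent of $\ve$;
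\item[\rm(3)] a ball about $x$ in $X_r$ is isomorphic to a ball of $(\hat X,\hat\sfd,\hat\mm)$.
\end{enumerate}
\end{theorem}

We first estimate the curvature of a family of smoothings of $F_0$, and then use it to build the spaces $\hat X$.

\subsection{The curvature of the smoothings}

Let $u:Z\to[1,2]$ be smooth and let $\ve\in(0,1]$. On $T^*(M\times Z)$ define
\begin{equation}\label{E:H}
E=\sqrt{|q|^2+\ve^2u(z)|P|^2},\qquad R=\sqrt{|P|^2+E^2},\qquad H_\ve=R+sE .
\end{equation}
Both $E$ and $R$ are Euclidean norms on each cotangent space. Hence $H_\ve$ is smooth away from zero and $H_\ve^2$ is strongly convex, so the dual norm $F_\ve$ is a Finsler structure. From
\[
|\xi|\le H_\ve(\xi)\le(1+s)\sqrt{1+2\ve^2}\,|\xi|,\qquad H_0\le H_\ve\le(1+3\ve)H_0
\]
we obtain
\begin{equation}\label{E:norms}
F_\ve\le|\cdot|_g\le(1+s)\sqrt{1+2\ve^2}\,F_\ve,\qquad F_\ve\le F_0\le(1+3\ve)F_\ve .
\end{equation}
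In particular $1\le|V|_g^2\le12$ when $F_\ve(V)=1$. The limit $F_0$ does not depend on $u$, whereas the following estimate does, uniformly in $\ve$.

\begin{proposition}\label{P:curv}
Let $\mm=e^{-\psi}\vol_g$, with $\psi$ any smooth function on $M\times Z$, and let $d=\dim(M\times Z)<N'<N<\infty$. For every $V=(v,w)$ with $F_\ve(V)=1$ there is a number $b\in[0,2]$ such that
\begin{equation}\label{E:alternative}
|w|^2+ub^2\ge s^2
\end{equation}
and
\begin{equation}\label{E:curv}
\Ric_N^{F_\ve}(V)\ge\Ric_{N'}^{g,\psi}(V)+\tfrac12b^2\Delta u-C\,|\nabla u|\big(|\nabla u|+|\nabla\psi|\big).
\end{equation}
Here $\Delta$ is the Laplace--Beltrami operator of $g_Z$, and $C$ depends only on $s$, $d$ and $N-N'$.
\end{proposition}

\begin{proof}
{\bf Step 1.} The geodesic equation.\\
We write $H=H_\ve$ and identify vectors with covectors through $g$. The geodesics of $F_\ve$ are the projections of the orbits of the Hamiltonian $H^2/2$, and their speed is $H$. The function $|P|^2$ lives on $T^*M$, and $E^2$ depends on $T^*M$ only through $|P|^2$. Hence these two functions Poisson commute. As $H$ is a function of them, the quantities $|P|$, $E$, $R$, $H$ and
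\[
\omega=H\Big(\frac ER+s\Big),\qquad b=\frac{\ve\,\omega\,|P|}{E}
\]
are constant along orbits. Since
\[
d\Big(\frac{H^2}2\Big)=\Big(\frac HR+\frac{\ve^2u\,\omega}{E}\Big)\,d\Big(\frac{|P|^2}{2}\Big)+\frac\omega E\,d\Big(\frac{|q|^2}2\Big)+\frac{\ve^2\omega|P|^2}{2E}\,du,
\]
Hamilton's equations read
\begin{equation}\label{E:Ham}
v=\Big(\frac HR+\frac{\ve^2u\,\omega}{E}\Big)P,\qquad \nabla_tP=0,\qquad
w=\frac\omega E\,q,\qquad \nabla_tq=-\frac{\ve^2\omega|P|^2}{2E}\,\nabla u .
\end{equation}
Differentiating $v$ and $w$ in time gives $\nabla_{\dot\gamma}\dot\gamma=f(\dot\gamma)$, where
\begin{equation}\label{E:force}
f=\Big(\langle\nabla u,w\rangle\,\zeta,\ -\tfrac12b^2\nabla u\Big),\qquad \zeta=\frac{\ve^2\omega}{E}\,P .
\end{equation}
Through the Legendre transform, $\omega$, $b^2$ and $\zeta$ are smooth functions of $V\ne0$. Where $v\ne0$, the function $b$ is smooth too and $\zeta=\ve b\,v/|v|$.

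Taking norms in \eqref{E:Ham} yields the two identities
\begin{equation}\label{E:two}
\omega^2=|w|^2+ub^2,\qquad |v|=A(\omega,b)+\ve ub,
\end{equation}
where
\[
A(\omega,b)=\omega\,a\Big(\frac{b}{\ve\omega}\Big),\qquad a(x)=\frac{x}{1+s\sqrt{1+x^2}} .
\]
Indeed $b/(\ve\omega)=|P|/E$ and $H|P|/R=\omega|P|/(E+sR)$. If $F_\ve(V)=H=1$, then $s\le\omega\le1+s$. This proves \eqref{E:alternative} and also $b\le\omega\le2$.

\smallskip
{\bf Step 2.} First derivative bounds, uniformly in $\ve$.\\
Fix $V$ with $F_\ve(V)=1$, and use the product of normal coordinates on $M$ and $Z$ centred at its foot point. All differentials below are evaluated on an arbitrary tangent vector to $T(M\times Z)$ at $V$. We claim that
\begin{equation}\label{E:lip}
|d(b^2)|+|d\zeta|\le C(s)\,Q,\qquad Q=|dv|+|dw|+|du| .
\end{equation}
By continuity we may assume $v\ne0$.

With $T=\sqrt{1+x^2}$ we have $a'(x)=(1+s/T)/(1+sT)^2$. Thus $a$ is increasing and concave on $[0,\infty)$, with $a(0)=0$ and $a\le1/s$. It follows that $A$ is concave and $1$-homogeneous, and that its partial derivatives satisfy
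\[
A_b\ge0,\qquad 0\le A_\omega\le\frac1s .
\]
Concavity and Euler's identity also give
\begin{equation}\label{E:third}
A_\omega+A_b\ge A(1,1)=\frac1{\ve+s\sqrt{1+\ve^2}}\ge\frac13 .
\end{equation}

Put $B=A_b+\ve u\ge\ve$. The first derivatives of $g$ vanish at the foot point, so differentiating \eqref{E:two} gives
\begin{align}
\omega\,d\omega&=\langle w,dw\rangle+ub\,db+\tfrac12b^2du,\notag\\
d|v|&=A_\omega\,d\omega+B\,db+\ve b\,du. \label{E:second}
\end{align}
Eliminating $db$, we find
\[
\big(\omega B+ubA_\omega\big)\,d\omega=B\big(\langle w,dw\rangle+\tfrac12b^2du\big)+ub\big(d|v|-\ve b\,du\big).
\]
The coefficient on the left is at least $sB$. Since $\omega\ge b$ and $u\ge1$, it is also at least $b(A_b+A_\omega)\ge b/3$, by \eqref{E:third}. Using the first bound for the first term on the right and the second bound for the second term, we obtain $|d\omega|\le C(s)Q$.

Now $b^2=(\omega^2-|w|^2)/u$ gives $|d(b^2)|\le C(s)Q$, and \eqref{E:second} gives $\ve|db|\le B|db|\le C(s)Q$. Finally $\ve b\le|v|$ by \eqref{E:two}, so
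\[
|d\zeta|\le\ve|db|+\frac{\ve b}{|v|}\,|dv|\le C(s)Q .
\]
This proves \eqref{E:lip}.

\smallskip
{\bf Step 3.} Conclusion.\\
By \eqref{E:force} and \eqref{E:lip}, we have $|f|+|Df|\le C|\nabla u|$. In the directions $\partial_{y^i}$ we have $Q=0$, so the first component of $f$ does not contribute to $\dv f$. In the directions $\partial_{z^j}$ we have $Q\le|\nabla u|$. Hence
\[
-\dv f=\tfrac12b^2\Delta u+\tfrac12\sum_j\partial_{z^j}(b^2)\,\partial_{z^j}u\ge\tfrac12b^2\Delta u-C|\nabla u|^2 .
\]
Lemma \ref{L:compare} now gives \eqref{E:curv}.
\end{proof}

\subsection{Construction of the local models}

The positive term in \eqref{E:curv} involves second derivatives of $u$, while the error involves only first derivatives. The next lemma exploits this difference.

\begin{lemma}\label{L:bump}
Let $o$ be a point of a Riemannian manifold without boundary and let $\Lambda,\eta>0$. There is a smooth function $\theta\ge0$, radial about $o$ and supported in any prescribed neighbourhood of $o$, such that
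\[
\theta+|\nabla\theta|\le\eta\quad\text{and}\quad\Hess\theta\ge-\eta\quad\text{everywhere},\qquad \Hess\theta\ge\Lambda\quad\text{near }o .
\]
\end{lemma}

\begin{proof}
Let $\sfd_o$ be the distance from $o$. Choose a radial cut-off $\phi$ that equals $1$ near $o$ and is supported in a small ball on which $\sfd_o$ is convex and $\sfd_o^2$ is smooth. Put
\[
\theta=2\Lambda\delta\,\phi\,\sqrt{\delta^2+\sfd_o^2}.
\]
Then $\Hess\theta=2\Lambda$ at $o$, and $\theta$ is convex on a fixed ball on which $\phi=1$. As $\delta\to0$, the $C^1$ norm of $\theta$ is $O(\delta)$, and so is its $C^2$ norm outside that ball. It suffices to take $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume $K\ge0$. Put $K_1=K+2$, and choose $N_1>n$ with $N'=N_1+N_2<N$. Let $x=(y_*,z_*)$ be the given point.

\smallskip
{\bf Step 1.} Inserting a germ of $M$ into a sphere.\\
Let $D=\max_M|\nabla\psi_M|$. Let $(S^n,g_0)\subset\R^{n+1}$ be the round sphere of radius $r_0$ centred at the origin, and fix $o\in S^n$. Identify neighbourhoods of $o$ and $y_*$ by normal coordinates. Let $\psi_0$ be the restriction to $S^n$ of the affine function whose gradient is tangent to $S^n$ at $o$ and which has the same $1$-jet at $o$ as $\psi_M$. Then $|\nabla\psi_0|\le D$ and
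\[
\Ric_{N_1}^{g_0,\psi_0}\ge\frac{n-1}{r_0^2}-\frac D{r_0}-\frac{D^2}{N_1-n}.
\]
Fix $r_0$, independently of $y_*$, so that the right-hand side is at least $K_1$.

Let $\phi:\R^n\to[0,1]$ be a cut-off supported in the unit ball and equal to $1$ near $0$. For small $\delta>0$ define on $S^n$
\[
g_\delta=g_0+\phi(y/\delta)\,(g_M-g_0),\qquad \psi_\delta=\psi_0+\phi(y/\delta)\,(\psi_M-\psi_0).
\]
The differences $g_M-g_0$ and $\psi_M-\psi_0$ have vanishing $1$-jets at $o$. By compactness of $M$, their second derivatives are bounded uniformly in $y_*$. Hence $(g_\delta,\psi_\delta)\to(g_0,\psi_0)$ in $C^1$ as $\delta\to0$, with second derivatives bounded uniformly in $\delta$ and $y_*$. So there is $\kappa\ge0$, independent of $y_*$ and of small $\delta$, such that
\begin{equation}\label{E:base}
\Ric_{N_1}^{g_\delta,\psi_\delta}\ge-\kappa\quad\text{on }S^n,\qquad \Ric_{N_1}^{g_\delta,\psi_\delta}\ge K_1\quad\text{outside }B_\delta(o).
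\end{equation}

We can now specify how small $r$ must be. We require that $L=L_r$ satisfy
\begin{equation}\label{E:L}
Ls^2\ge K_1+12\kappa .
\end{equation}
This condition does not depend on $x$, and it implies $L\ge K_1$. From now on $Z=Z_r$ is fixed.

\smallskip
{\bf Step 2.} Choice of the potential.\\
Apply Lemma \ref{L:bump} on $Z$ at $z_*$, with $\Lambda=4L$ and $\eta=\eta_2\le1$. Call the resulting function $\theta_2$ and put $u=1+\theta_2$. If $k=1$, we apply the lemma on $\R$, with a support containing no endpoint of $Z$ other than possibly $z_*$. As $\theta_2$ is even about $z_*$, the function $u$ then extends smoothly by reflection to the double of $Z$.

Let $D'=D+\max_Z|\nabla\psi_Z|+1$, and let $C$ be the constant of Proposition \ref{P:curv} with $d=n+k$. We take $\eta_2$ so small that
\begin{equation}\label{E:eta2}
4\eta_2+C\eta_2(\eta_2+D')\le1 .
\end{equation}
Let $W$ be an open neighbourhood of $z_*$ in $Z$ on which $\Delta u\ge4L$. Fix a smooth function $\chi:Z\to[0,1]$ supported in $W$ and equal to $1$ near $z_*$.

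\smallskip
{\bf Step 3.} Choice of the measure.\\
Apply Lemma \ref{L:bump} on $(S^n,g_0)$ at $o$, with $\Lambda=K_1+\kappa+1$ and $\eta=\eta_1$, and call the resulting function $\theta_1$. Since $g_\delta\to g_0$ in $C^1$, for small $\delta$ we have $\Hess_{g_\delta}\theta_1\ge K_1+\kappa$ on $B_\delta(o)$. Outside this ball $g_\delta=g_0$. By \eqref{E:base}, on all of $S^n$,
\begin{equation}\label{E:base2}
\Hess_{g_\delta}\theta_1\ge-\eta_1,\qquad \Ric_{N_1}^{g_\delta,\psi_\delta}+\Hess_{g_\delta}\theta_1\ge K_1-\eta_1 .
\end{equation}

On $\hat X=S^n\times Z$ put
\[
g=g_\delta+g_Z,\qquad \psi(y,z)=\psi_\delta(y)+\psi_Z(z)+(1-\chi(z))\,\theta_1(y),\qquad \hat\mm=e^{-\psi}\vol_g .
\]
The gradient of $(1-\chi)\theta_1$ is $O(\eta_1)$, and its Hessian is $(1-\chi)\Hess_{g_\delta}\theta_1+O(\eta_1)$. The constants depend on $\chi$, which is already fixed, and not on small $\delta$. By \eqref{E:CS} and \eqref{E:fibre}, for $|V|_g^2\le12$,
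\[
\Ric_{N'}^{g,\psi}(V)\ge\Ric_{N_1}^{g_\delta,\psi_\delta}(v)+(1-\chi)\Hess_{g_\delta}\theta_1(v,v)+L|w|^2-O(\eta_1).
\]
Choose first $\eta_1$ and then $\delta$ sufficiently small. Then $|\nabla\psi|\le D'$, and \eqref{E:base} and \eqref{E:base2} give, for $|V|^2_g\le12$,
\begin{equation}\label{E:cases}
\Ric_{N'}^{g,\psi}(V)\ge
\begin{cases}
K_1|v|^2+L|w|^2-1&\text{if }z\notin W,\\
-\kappa|v|^2+L|w|^2-1&\text{if }z\in W.
\end{cases}
\end{equation}

\smallskip
{\bf Step 4.} The curvature bound.\\
Let $F_\ve$ be the Finsler structure on $\hat X$ defined by \eqref{E:H} from $g_\delta$, $g_Z$ and $u$. Let $F_\ve(V)=1$, so that $1\le|V|_g^2\le12$, and let $b$ be given by Proposition \ref{P:curv}.

Suppose first that $z\notin W$. Since $b\le2$ and $k\le2$, we have $\frac12b^2\Delta u\ge-4\eta_2$. Hence \eqref{E:curv}, \eqref{E:eta2} and \eqref{E:cases} give
\[
\Ric_N^{F_\ve}(V)\ge K_1|v|^2+L|w|^2-2\ge K_1-2=K .
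\]
Suppose next that $z\in W$. Then $\frac12b^2\Delta u\ge2Lb^2\ge Lub^2$. Using also \eqref{E:alternative} and \eqref{E:L}, we get
\[
\Ric_N^{F_\ve}(V)\ge-12\kappa+L\big(|w|^2+ub^2\big)-2\ge Ls^2-12\kappa-2\ge K .
\]
The bi-Lipschitz bound in (1) is \eqref{E:norms}. If $k=1$, the boundary is a mirror because $u$ extends by reflection and \eqref{E:H} is even in $q$. This proves (1).

\smallskip
{\bf Step 5.} The limit space.\\
Let $\hat\sfd$ be the length distance of the norm $F_0$ built from $g_\delta$ and $g_Z$ by \eqref{E:H0}. Then (2) follows from \eqref{E:norms}. Near $(o,z_*)$ we have $g_\delta=g_M$ and $\chi=1$, so that $\psi=\psi_M+\psi_Z$. Moreover $F_0$ does not involve $u$. Thus the identification of Step 1, together with the identity of $Z$, preserves both $F_0$ and the measure on neighbourhoods of $x$ and $(o,z_*)$. Choose $t>0$ so that these neighbourhoods contain the balls of radius $3t$. As both distances are length distances, the balls of radius $t$ are isomorphic. This proves (3).
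\end{proof}

\subsection{Proof of the main results}

\begin{lemma}\label{L:surfaces}
Every metric measure space $(Y,\sfd_Y,\mm_Y)$ is a measured Gromov--Hausdorff limit of closed weighted Riemannian surfaces.
\end{lemma}

\begin{proof}
By a theorem of Cassorla \cite{C}, every compact length space is a Gromov--Hausdorff limit of closed smooth Riemannian surfaces. Let $f_j:M_j\to Y$ be the corresponding Borel $\ve_j$-isometries, with $\ve_j\to0$. Choose finitely supported measures $\sum_ic_{ij}\delta_{y_{ij}}$ converging weakly to $\mm_Y$, and points $x_{ij}\in M_j$ with $\sfd_Y(f_j(x_{ij}),y_{ij})\le\ve_j$. Let $\nu_{ij}$ be a smooth probability measure supported in $B_{\ve_j}(x_{ij})$, and put
\[
\mm_j=\sum_ic_{ij}\nu_{ij}+\frac1j\,\frac{\vol_{M_j}}{\vol(M_j)} .
\]
These measures have smooth positive densities, and $(f_j)_\sharp\mm_j\to\mm_Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:nogo}]
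We may assume $N<\infty$, since lowering $N$ weakens (C). Take $k=2$ in the case of closed manifolds and $k=1$ in the case with boundary. Choose $N_2\in(k,N-2)$ and $s\in(0,1]$ with $1+s<\lambda$.

Let $M$ be any closed weighted Riemannian surface, and let $X_r$ be as in Theorem \ref{T:main}, with $r$ small. For each $x\in X_r$ and all small $\ve$, the manifold $(\hat X,F_\ve,\hat\mm)$ belongs to $\cC$ by (C). Then $(\hat X,\hat\sfd,\hat\mm)\in\cC$ by (S), and so $X_r\in\cC$ by (L).

The projection $X_r\to M$ preserves the measure. By \eqref{E:dist}, it changes distances by at most $\operatorname{diam}Z_r\le\pi r$. Hence $X_r\to M$ as $r\to0$, and $M\in\cC$ by (S). Lemma \ref{L:surfaces} and a last application of (S) conclude the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dense}]
We may assume $K\ge0$. Let $M$ be a closed weighted Riemannian surface. Apply Theorem \ref{T:main} with $k=1$, $N_2\in(1,N-2)$, and $K+1$ in place of $K$. By Lemma \ref{L:stable}, each space $(\hat X,\hat\sfd,\hat\mm)$ satisfies $\CD(K,N)$ and $\CD_1(K,N)$. A geodesic joining two points of a ball of radius $t/3$ stays in the concentric ball of radius $t$. By (3), the space $X_r$ therefore satisfies both conditions locally. Since $X_r\to M$ as $r\to0$, Lemma \ref{L:surfaces} and a diagonal argument give the claim.
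\end{proof}

The same argument with $k=2$ shows that local positive curvature imposes no restriction on the fundamental group and does not force compactness.

\begin{corollary}
Let $K\in\R$.
\begin{enumerate}
\item[\rm(1)] For every closed manifold $M$ of dimension $n\ge2$ and every $N\in(n+2,\infty)$, the product $M\times S^2$ carries a geodesic distance and a smooth measure satisfying $\CD(K,N)$ locally. In particular, for $N\in(6,\infty)$, every finitely presented group is the fundamental group of a closed $6$-manifold satisfying $\CD(K,N)$ locally.
\item[\rm(2)] For every $N\in(4,\infty)$ there is a non-compact, complete, homogeneous geodesic space with exponential volume growth that satisfies $\CD(K,N)$ locally.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion of (1) follows from Theorem \ref{T:main} and Lemma \ref{L:stable} as above. The second follows because every finitely presented group is the fundamental group of a closed $4$-manifold.

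For (2), let $M$ be a closed hyperbolic surface with its area measure. The universal cover of $X_r$ is $\mathbb H^2\times Z_r$ with the norm $F_0$ and the product measure. It is locally isomorphic to $X_r$, it is homogeneous, and by \eqref{E:dist} it has exponential volume growth.
\end{proof}

\begin{remark}
There is no conflict with the globalization theorem of \cite{CM}, because the spaces $X_r$ branch heavily. Let $y(t)$ be a unit speed minimizing geodesic of $M$ and let $z(t)$ be any $s$-Lipschitz curve in $Z_r$. By \eqref{E:H0} and \eqref{E:dist}, the curve $(y(t),z(t))$ is a geodesic of $X_r$. Each choice of $u$ selects some of these geodesics in the limit $\ve\to0$, and different neighbourhoods use different selections.
\end{remark}

\begin{remark}
We do not claim that the thresholds on $N$ are optimal. They come from using a base of dimension $2$ and a positively curved fibre, which needs dimension $1$ if a boundary is allowed and dimension $2$ if not. The argument says nothing about $N\le3$, nor about $N\le4$ in the version of Theorem \ref{T:nogo} for closed manifolds.
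\end{remark}

\end{document}
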